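\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\Op}{O_{\prec}}
\newcommand{\bq}{\bar q}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Mesoscopic fluctuations of random band matrices:\\ from Altshuler--Shklovskii to Poisson statistics}
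\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a central limit theorem for mesoscopic linear statistics, eigenvalue counts included, of one-dimensional Gaussian block band matrices with block size $W$ and any size polynomial in $W$. The energy window may have any length from $W^{-\epsilon}$ down to $W^{\epsilon}$ times the Thouless energy or, in the localized phase, down to a power of $W$ below $W^{-2}$, the level spacing in one localization length. In this whole range the variance is given by one explicit form factor, $e^{-t_*/t}I_0(t_*/t)$ with $t_*\asymp W^2$. Above the scale $W^{-2}$ we obtain the Altshuler--Shklovskii formula, which had been proved for smooth statistics on scales larger than $W^{-1/3}$. Below it we obtain the white noise of a Poisson process. The crossover between the two confirms a prediction of the supersymmetric sigma model. The proof reduces the variance to the mean absorption of a long lossy wire and computes the latter with an approximate martingale.
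\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Let $W,n\ge2$ be integers and $N=nW$. Fix $0<s<1/2$ and put $s_0=1-2s$. We take independent $W\times W$ random matrices of three kinds: GUE matrices $A_1,\dots,A_n$ with entries of variance $s_0/W$, GUE matrices $A_0,A_{n+1}$ with entries of variance $s/W$, and matrices $B_1,\dots,B_{n-1}$ with independent centered complex Gaussian entries of variance $s/W$. We study the $N\times N$ band matrix
\begin{equation}\label{H}
H=\begin{pmatrix}
A_0+A_1&B_1&&\\
B_1^*&A_2&\ddots&\\
&\ddots&\ddots&B_{n-1}\\
&&B_{n-1}^*&A_n+A_{n+1}
\end{pmatrix}.
\end{equation}
This is the Wegner orbital model with Neumann boundary conditions. The variances in each row add up to one, so the limiting density of states is the semicircle law. Our subject is the fluctuation of $\tr f((H-E)/\ell)$ when the window length $\ell$ is mesoscopic, $N^{-1}\ll\ell\ll1$.

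For an invariant ensemble and a smooth $f$, this fluctuation is of order one and is described by the $H^{1/2}$ Gaussian noise. For a Poisson process, the variance is proportional to the number of points in the window. Berggren and Duits \cite{BD} and Lambert \cite{Lambert} described the passage between these behaviors for ensembles whose eigenvalues are deleted independently at random. Thinning is a solvable substitute for the transition caused by Anderson localization, and band matrices are among the motivations given in \cite{Lambert}. Here we treat the band matrix itself.

Two scales are expected to matter. The first is the \emph{Thouless energy} $n^{-2}$, the inverse of the time needed to diffuse across the system. Above it, Altshuler and Shklovskii \cite{AS} predicted that the number of eigenvalues in the window has variance of order $n\sqrt\ell$. The second scale is $W^{-2}$, the level spacing of a piece of the matrix whose size is the localization length $W^2$ \cite{FM}. If $N\gg W^2$, the diffusive picture must break down at $\ell\asymp W^{-2}$ and give way to Poisson statistics. This crossover is beyond perturbation theory. It was computed non-rigorously in the supersymmetric sigma model \cite{MMA,MM}, starting from an exact solution found by Skvortsov and Ostrovsky \cite{SO}.

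The closest rigorous work is that of Erd\H{o}s and Knowles \cite{EK1,EK2}. They proved the Altshuler--Shklovskii formulas and Gaussian fluctuations for a wide class of band matrices in any dimension $d$, for smooth test functions and $\ell\gg W^{-d/3}$. More recent progress in dimension one concerns eigenvectors and windows containing a bounded number of eigenvalues. Delocalization and random matrix statistics for $W\gg\sqrt N$ are established in \cite{SS,YY,ER}, localization on the scale $W^2$ in \cite{Drogin}, and Poisson statistics for $W^2\ll N/\log N$ in \cite{FZ}. Ghosal and Remy \cite{GR} proved convergence of the local statistics when $N\asymp W^2$. To our knowledge, the Altshuler--Shklovskii formula had not been proved below the scale $W^{-1/3}$, nor for eigenvalue counts, and its crossover to Poisson statistics had not been proved.

\subsection{Main results}

For $E\in(-2,2)$ we set
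\begin{equation}\label{defs}
\varrho=\frac{\sqrt{4-E^2}}{2\pi},\qquad t_*=2s(4-E^2)^{3/2}W^2,\qquad \K(u)=e^{-1/u}I_0(1/u)\quad(u>0).
\end{equation}
Here and below $I_0,I_1,K_0,K_1$ are the modified Bessel functions. We have $\K(u)\sim\sqrt{u/2\pi}$ as $u\to0$ and $\K(u)\to1$ as $u\to\infty$. We write $\hat f(u)=\int f(x)e^{iux}dx$ and $f_\ell(x)=f((x-E)/\ell)$.

\begin{theorem}\label{thm:main}
Fix $E\in(-2,2)$ and $\epsilon>0$. There is $c>0$ with the following property. Let $W\to\infty$, and let $n$ and $\ell$ depend on $W$ in such a way that
\begin{equation}\label{range}
n\le W^{1/\epsilon},\qquad \max\{W^{\epsilon}n^{-2},\,W^{-2-c}\}\le\ell\le W^{-\epsilon}.
\end{equation}
Let $f$ be a real function of bounded variation with compact support and $\int f^2>0$. Put $\tau_W=\ell t_*$ and
\begin{equation}\label{V}
\mathcal V_W(f)=\frac{N\varrho\ell}{2\pi}\int_\R|\hat f(u)|^2\,\K\Big(\frac{|u|}{\tau_W}\Big)du .
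\end{equation}
Then
\[
\frac{\Var\tr f_\ell(H)}{\mathcal V_W(f)}\to1\qquad\text{and}\qquad
\frac{\tr f_\ell(H)-\E\tr f_\ell(H)}{\sqrt{\mathcal V_W(f)}}\Rightarrow\mathcal N(0,1).
\]
\end{theorem}

Up to a constant, $\tau_W$ is the number of eigenvalues in the window per localization length. The asymptotics of $\K$, together with $|\hat f(u)|\le C/(1+|u|)$, give three regimes.

\begin{corollary}\label{cor:regimes}
Under the assumptions of Theorem~\ref{thm:main}, $\Var\tr f_\ell(H)$ is asymptotic to
\begin{align*}
&\frac{N\varrho\ell}{(2\pi)^{3/2}\sqrt{\tau_W}}\int_\R|\hat f(u)|^2|u|^{1/2}du&&\text{if }\tau_W\to\infty,\\
&\frac{N\varrho\ell}{2\pi}\int_\R|\hat f(u)|^2e^{-\tau/|u|}I_0(\tau/|u|)\,du&&\text{if }\tau_W\to\tau\in(0,\infty),\\
&N\varrho\ell\int_\R f(x)^2dx&&\text{if }\tau_W\to0 .
\end{align*}
\end{corollary}

The first line is the Altshuler--Shklovskii formula and describes an $H^{1/4}$ Gaussian noise. The last line is the white noise of a Poisson process. For eigenvalue counts, the whole interpolation has a closed form.

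\begin{corollary}\label{cor:count}
Under \eqref{range}, the number of eigenvalues of $H$ in $[E,E+\ell]$ is asymptotically Gaussian, with variance asymptotic to
\[
\frac4\pi\,N\varrho\ell\;\Im\big[(I_0K_0+I_1K_1)\big(e^{-i\pi/4}\sqrt{2\tau_W}\big)\big].
\]
This is asymptotic to $n\sqrt\ell/(2\pi^2\sqrt{\pi s\varrho})$ if $\tau_W\to\infty$, and to $N\varrho\ell$ if $\tau_W\to0$.
\end{corollary}

The transition differs from the one produced by thinning in two ways. For thinned ensembles, the critical fluctuation is the sum of a Gaussian noise and an independent Poisson process, whereas here it is Gaussian with a new covariance. Moreover, thinning makes the large scales Poissonian, whereas localization makes the small scales Poissonian and leaves the large ones rigid.

We treat only the complex Gaussian model \eqref{H}. The theorem does not cover windows smaller than $W^\epsilon n^{-2}$, where the $H^{1/2}$ noise is expected to emerge. In the Poisson regime it stops at $W^{-2-c}$.

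\subsection{Overview of the rest of the paper}

In Section~\ref{sec:outline} we state three propositions and deduce the main results from them. Section~\ref{sec:step} analyzes one step of the Schur complement recursion for $H$. Section~\ref{sec:Q} computes the mean absorption, and Section~\ref{sec:var} converts it into a variance. Boundary terms are estimated in Appendix~\ref{app}.

Several ingredients come from earlier work. The Schur complement recursion is the Markov chain of Schenker \cite{Schenker}. Counting eigenvalues through a phase martingale is the idea of the Brownian carousel \cite{VV}. The one-step estimates use Gaussian integration by parts as in \cite{PS}, and the appendix uses the method of characteristics as in \cite{vSW}. The reflection eigenvalues of an idealized absorbing wire were studied in \cite{BPB,BC}. Ratios of determinants were used to compare such idealized wires with the sigma model in \cite{Rejaei}, and our function \eqref{Psistar} is the solution found in \cite{SO}. We use no supersymmetric integral and no local law for band matrices.

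We write $\av X=W^{-1}\tr X$ and $\Im X=(X-X^*)/2i$. The operator, Hilbert--Schmidt and trace norms are $\|X\|$, $\|X\|_2$ and $\|X\|_1$. The number of negative eigenvalues of a Hermitian matrix $X$ is $\nu(X)$. The letter $D$ denotes an arbitrarily large fixed constant. We write $X\prec Y$, or $X=\Op(Y)$, if for all $\varepsilon,D>0$ we have $\mathbb P(|X|>W^\varepsilon Y)\le W^{-D}$ for large $W$, uniformly in the parameters. All our variables have moments bounded by powers of $W$, so such bounds pass to expectations, conditional expectations and $L^p$ norms.

We shall use the following result \cite[Theorem~3]{PSSS}. Let $X$ be the sum of a deterministic Hermitian matrix of size $N'$ and a block diagonal matrix with independent GUE blocks, normalized as above. Then the number $\mathcal N_I$ of eigenvalues of $X$ in an interval $I$ satisfies
\begin{equation}\label{minami}
\E\big[\mathcal N_I(\mathcal N_I-1)\cdots(\mathcal N_I-p+1)\big]\le(CN'|I|)^p,\qquad p\ge1.
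\end{equation}

\section{Outline of the proof}\label{sec:outline}

\subsection{The open chain}

We may assume $\epsilon\le1/10$. Let $z=E+iy$ with $0\le y\le CW^{-\epsilon}$. Except in Proposition~\ref{prop:var}, its proof and Section~\ref{sec:proof}, the energy $E$ may vary in a compact subset of $(-2,2)$, and the estimates are uniform. Let $m=m(z)$ be the Stieltjes transform of the semicircle law, and put
\[
\omega=z+(1-s)m,\qquad\eta=\Im\omega .
\]
Then $m=-1/(\omega+sm)$, $|m|\le1$ and $\eta\asymp1$. Define
\begin{equation}\label{riccati}
\Sigma_1=A_0,\qquad\Sigma_{x+1}=-B_x^*(\Sigma_x+A_x-z)^{-1}B_x .
\end{equation}
When we study this recursion alone, we continue it indefinitely with blocks distributed as $(A_1,B_1)$. We write $\E_x$ for the expectation given $A_0$ and $(A_j,B_j)_{j<x}$. If $H^{(x)}$ is the upper left corner of $H$ made of $x$ block rows, and $\mathcal B_x$ is $B_x$ padded with zero blocks, then
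\begin{equation}\label{herglotz}
\Sigma_{x+1}=-\mathcal B_x^*(H^{(x)}-z)^{-1}\mathcal B_x .
\end{equation}
We set
\[
P_x=-\Im\Sigma_x\ge0,\qquad M_x=(\Sigma_x-\omega)^{-1},\qquad T_x=4\eta M_x^*P_xM_x,\qquad Q_x=\tr T_x .
\]
Physically, the rest of the chain has been replaced by an ideal lead with self-energy $\omega$. The reflection matrix is $S=1+2i\eta M$, and $T=1-S^*S$. Thus $0\le T\le1$, and $Q$ is the total absorption.

The identity $\Im M=M^*(P+\eta)M=M(P+\eta)M^*$ gives
\begin{equation}\label{basic}
\|M\|+\|P^{1/2}M\|+\|MP^{1/2}\|+\|P^{1/2}MP^{1/2}\|\le C,\qquad
\|P^{1/2}M\|_2^2=\|MP^{1/2}\|_2^2=\frac Q{4\eta}.
\end{equation}
A dot denotes the derivative in $z$. By \eqref{herglotz}, $y\dot\Sigma=P^{1/2}VP^{1/2}$ with $\|V\|\le1$. Hence
\begin{equation}\label{dot}
y\|M\dot\Sigma M\|\le C,\qquad y\|M\dot\Sigma M\|_1+y^2\|M\dot\Sigma M\|_2^2\le CQ .
\end{equation}
The logarithmic determinant of the open chain of length $L$ is
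\[
\Lambda_L(z)=\tr\log(H^{(L-1)}-z)+\tr\log(\Sigma_L-\omega),
\]
with arguments in $[-\pi,0]$. Finally, put
\[
\theta=\frac1{s(4-E^2)W},\qquad q=\sqrt{t_*y},\qquad\bq=1+q .
\]
We shall often use that $\theta t_*=4\pi\varrho W$, $y\asymp q^2/W^2$ and $\bq\le CW^{1-\epsilon/2}$.

\subsection{Three estimates}

We shall see that $\dot\Lambda_L$ is essentially a martingale in $L$, whose increments have variance $-\theta\,\partial_z\partial_{\bar z}Q_x$. In turn, $Q_x$ has drift $\theta(q^2-Q_x^2)$. If $q\gg1$, then $Q_x$ stays close to $q$, and this gives the Altshuler--Shklovskii formula. If $q\lesssim1$, then $Q_x$ does not concentrate and satisfies no closed equation. Its mean is nevertheless given by
\begin{equation}\label{Phi}
\Phi(q)=2q^2\,(I_0K_0+I_1K_1)(2q)=\frac12\int_0^\infty\big(1-e^{-2q^2u}\big)\K(u)\frac{du}{u^2}.
\end{equation}
The second equality follows from $(I_jK_j)(\kappa)=\frac12\int_0^\infty e^{-\kappa^2/2u-u}I_j(u)\,du/u$, see \cite[6.653]{GradRyz}, by integrating by parts with $\big(ue^{-u}(I_0+I_1)\big)'=e^{-u}I_0$. For $q\ge1$ we have $\Phi(q)=q+O(1)$.

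\begin{proposition}\label{prop:Q}
Let $y\ge W^{-D}$, $L\le W^D$ and $\overline Q=L^{-1}\sum_{x\le L}\E Q_x$. Then $Q_x\prec\bq$ for $x\le W^D$, and there are absolute constants $c_0,C_0>0$ such that
\begin{align}
\overline Q&\prec q+W^{-1/4},\label{Q1}\\
|\overline Q-\Phi(q)|&\prec1+q^2/W+W/L\qquad\text{if }q\ge1,\label{Q2}\\
|\overline Q-\Phi(q)|&\prec(q+q^{-1})^{C_0}\big(W^{-c_0}+W/L\big).\label{Q3}
\end{align}
\end{proposition}

Put $\mathcal X(z)=\dot\Lambda_L(z)-\E\dot\Lambda_L(z)$ and
\[
\mathcal C(z,z')=2\pi\varrho LW\int_0^\infty e^{it(z-\overline{z'})}\K(t/t_*)\,dt .
\]
Note that $y^2\mathcal C(z,z)\asymp L\min(Wy,\sqrt y)$.

\begin{proposition}\label{prop:var}
Fix $E$ and let $\alpha=\epsilon/10$. There is $\gamma\in(0,\alpha/10)$ such that the following holds. Suppose that $W^{-2-\gamma/2}\le\ell\le W^{-\epsilon}$ and $L\asymp W^\alpha\ell^{-1/2}$, and put $\sigma^2=L\min(W\ell,\sqrt\ell)$. For any fixed $C$, uniformly over $z,z'$ within distance $C\ell$ of $E$, with imaginary parts $y,y'\ge W^{-D}$:
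\begin{enumerate}
\item[(a)] $\E|\mathcal X(z)|^2=(1+o(1))\,\mathcal C(z,z)$ if $y\ge W^{-\gamma}\ell$;
\item[(b)] $\E\,\mathcal X(z)\mathcal X(z')=o(\sigma^2/\ell^2)$ if $y,y'\ge\ell/C$;
\item[(c)] $y^2\,\E|\mathcal X(z)|^2\prec W^{-\gamma/4}\sigma^2$ if $y\le W^{-\gamma}\ell$;
\item[(d)] $y^2|\mathcal X(z)|^2\prec W^{\gamma}\sigma^2$.
\end{enumerate}
\end{proposition}

To \emph{cut} $H$ at $x$ means to delete $B_x$ and to add independent copies of $A_0$ to the diagonal blocks $x$ and $x+1$. This produces two independent matrices $H',H''$ of the form \eqref{H}.

\begin{proposition}\label{prop:cut}
Let $n\le W^D$ and $2\le x\le n-2$. Each of the variables
\[
\nu(H-E)+\tfrac1\pi\Im\Lambda_n(E),\qquad\nu(H-E)-\nu(H'-E)-\nu(H''-E)
\]
differs from its expectation by $\Op(1)$.
\end{proposition}

\subsection{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
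Take $c=\gamma/2$. Almost surely,
\begin{equation}\label{bv}
\tr f_\ell(H)=-\int\nu(H-E')\,df_\ell(E'),
\end{equation}
and the total variation of $df_\ell$ does not depend on $\ell$. In the notation of Proposition~\ref{prop:var}, we have $\sigma^2\ge W^{\alpha/2}$ and $\mathcal V_W(f)\asymp n\sigma^2/L$.

\emph{Step 1: cutting.} Cut $H$ in the middle, cut each half in the middle, and so on. Stop after $k$ generations, when the $2^k$ pieces have lengths $L\asymp W^\alpha\ell^{-1/2}$. By \eqref{range}, $2^k\ge W^{\epsilon/3}$. By Proposition~\ref{prop:cut} and \eqref{bv}, each cut changes the centered statistic by a centered variable whose $L^2$ norm is $\Op(1)$. The $2^j$ cuts of generation $j$ are made in independent matrices. The total change therefore has $L^2$ norm $\prec\sum_{j<k}2^{j/2}\le C2^{k/2}$, which is $o(\mathcal V_W(f)^{1/2})$. It remains to study a sum of $2^k$ independent pieces.

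\emph{Step 2: one piece.} Let $H$ now have length $L$, and let $y_0=W^{-D}$ with $D$ large. The difference $\Im\Lambda_L(E')-\Im\Lambda_L(E'+iy_0)$ is at most $\pi LW$ in absolute value. By \eqref{herglotz} it is at most $1$, unless $\|B_{L-1}\|>W$ or $H^{(L-1)}$ has an eigenvalue within $y_0^{1/3}$ of $E'$. By \eqref{minami}, its $L^4$ norm is thus bounded. We combine this with Proposition~\ref{prop:cut} and \eqref{bv}, and write
\[
\Lambda_L(E'+iy_0)=\Lambda_L(E'+i\ell)-i\int_{y_0}^\ell\dot\Lambda_L(E'+iy)\,dy .
\]
After an integration by parts in the first term, we obtain
\begin{equation}\label{contour}
\tr f_\ell(H)-\E\tr f_\ell(H)=-\frac1\pi\Im\int_{y\ge y_0}\mathcal X(z)\,\mathfrak m(dz)+\mathcal R,\qquad\|\mathcal R\|_{L^4}\prec1,
\end{equation}
where $z=E'+iy$ and
\[
\mathfrak m(dz)=f_\ell(E')\,dE'\,\delta_\ell(dy)+i\,df_\ell(E')\,\mathbf 1_{0<y<\ell}\,dy .
\]
By (d), the $L^4$ norm of \eqref{contour} is $\Op(W^{\gamma/2}\sigma)$.

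\emph{Step 3: its variance.} Consider $\ell^2\sigma^{-2}\big(\E\mathcal X(z)\overline{\mathcal X(z')}-\mathcal C(z,z')\big)$ as a function of $(z-E)/\ell$ and $(z'-E)/\ell$ in the upper half-plane. It is holomorphic in the first variable and antiholomorphic in the second. By (a), it is locally bounded and tends to zero on the diagonal. By Montel's theorem and the identity theorem, it tends to zero locally uniformly.

Next, (a) and (c) show that the part $y\le\varepsilon\ell$ of the integral in \eqref{contour} has $L^2$ norm at most $(C\varepsilon^{1/4}+o(1))\sigma$. The same bound holds for the corresponding Gaussian integral with covariance $\mathcal C$. Using (b), we conclude that
\[
\Var\tr f_\ell(H)=\frac1{2\pi^2}\iint\mathcal C(z,z')\,\mathfrak m(dz)\overline{\mathfrak m(dz')}+o(\sigma^2).
\]
For $t>0$ we have $\int e^{itz}\mathfrak m(dz)=e^{-t\ell}\hat f_\ell(t)+(1-e^{-t\ell})\hat f_\ell(t)=\hat f_\ell(t)$. So the main term is \eqref{V} with $N$ replaced by $LW$.

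\emph{Step 4: summation.} Adding the variances of the pieces proves the first claim. Since $W^{2\gamma}2^{-k}\le W^{-\epsilon/4}$, the fourth moment bound of Step 2 implies Lyapunov's condition, and the second claim follows.
\end{proof}

Corollary~\ref{cor:regimes} follows by dominated convergence. For Corollary~\ref{cor:count}, take $f=\mathbf 1_{[0,1]}$, so that $|\hat f(u)|^2=2(1-\cos u)/u^2$. Continue \eqref{Phi} analytically to $2q^2=-i\tau_W$ and take real parts.

\section{One step of the recursion}\label{sec:step}

Fix a deterministic matrix $\Sigma$ with $\Im\Sigma\le0$, and define $M,P,Q$ as above. Let $(A,B)$ be distributed as $(A_1,B_1)$. Put $K=\Sigma+A-z$ and $\Sigma^+=-B^*K^{-1}B$. For $\zeta$ in a small fixed disc around $\omega$, let $M(\zeta)=(\Sigma-\zeta)^{-1}$, $M^+(\zeta)=(\Sigma^+-\zeta)^{-1}$ and
\[
\G=\begin{pmatrix}K&B\\B^*&-\zeta\end{pmatrix}^{-1},\qquad G=\G_{11}=\big(K+BB^*/\zeta\big)^{-1}.
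\]
The other blocks are
\begin{equation}\label{blocks}
\G_{22}=M^+(\zeta),\qquad\G_{12}=-K^{-1}BM^+(\zeta)=GB/\zeta,\qquad\G_{21}=-M^+(\zeta)B^*K^{-1}=B^*G/\zeta .
\end{equation}
Also $\partial_\zeta G=\G_{12}\G_{21}$. The matrix $\Sigma$ may be very large, and no constant below depends on it.

\subsection{A priori bounds}

\begin{lemma}\label{lem:apriori}
For each $p$ and all large $W$, the norms $\|\G\|$, $\|M^{-1}\G_{1j}\|$ and $\|\G_{j1}M^{-1}\|$, $j=1,2$, are bounded in $L^p$.
\end{lemma}

\begin{proof}
Let $R\ge1\ge\varepsilon$, and suppose that $\|A\|+\|B\|\le R$ and $|G^{-1}v|\le\varepsilon^2$ for a unit vector $v$. Taking the imaginary part of $v^*G^{-1}v$ gives $|B^*v|\le C\varepsilon$. Hence $|Kv|\le CR\varepsilon$ and $|\Sigma v|\le CR$. The set of unit vectors with $|\Sigma v|\le CR$ has an $\varepsilon$-net of cardinality $(CR/\varepsilon)^{2W}$ for the norm $|v|+|\Sigma v|$. Some point $u$ of the net satisfies $|B^*u|+|Ku|\le CR\varepsilon$. For fixed $u$, the Gaussian vectors $B^*u$ and $Au$ are independent, and this event has probability at most $(CR\varepsilon)^{4W-2}$. Choosing $R=\varepsilon^{-1/12}$, we get for small $\varepsilon$
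\[
\mathbb P(\|G\|\ge\varepsilon^{-2})\le(C\varepsilon)^W+\exp(-cW\varepsilon^{-1/6}).
\]
This bounds $G$, and then $\G$ by \eqref{blocks}. The equation for $\G$ gives
\[
M^{-1}\G_{1j}=\delta_{1j}-(A-z+\omega)\G_{1j}-B\G_{2j},
\]
and similarly on the other side.
\end{proof}

Let $\X=\left(\begin{smallmatrix}A&B\\B^*&0\end{smallmatrix}\right)$. We use two standard Gaussian inequalities for functions of $\X$:
\begin{equation}\label{gauss}
\|\phi-\E\phi\|_{L^p}\le\frac{C_p}{\sqrt W}\big\|\,\|\nabla\phi\|_2\big\|_{L^p},\qquad
|\Cov(\phi,\psi)|\le\frac CW\big\|\,\|\nabla\phi\|\,\big\|_{L^2}\big\|\,\|\nabla\psi\|_1\big\|_{L^2}.
\end{equation}
The second comes from the interpolation formula for Gaussian covariances. We apply them for $y>0$; the case $y=0$ follows by letting $y\to0$.

In an expression such as $v^*Gw$, we call the vectors \emph{normalized} if $|M^*v|\le1$ and $|Mw|\le1$. By Lemma~\ref{lem:apriori} and \eqref{gauss}, the following holds for products of a bounded number of resolvents $\G$.
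\begin{quote}
Normalized traces fluctuate by $O(W^{-1})$, and matrix elements between normalized vectors by $O(W^{-1/2})$, in every $L^p$. The covariance of a normalized trace with either kind of quantity is $O(W^{-2})$.
\end{quote}

\subsection{Means and covariances}

Put
\[
g=\E\av G,\qquad h=\E\av{\G_{22}},\qquad\hat\zeta=z+s_0g+sh,\qquad\hat M=M(\hat\zeta),\qquad\delta=|\av M-m| .
\]
The first three are holomorphic functions of $\zeta$.

\begin{lemma}\label{lem:mean}
For normalized vectors, $\E\,v^*Gw=v^*\hat Mw+O(W^{-2})$. There are $\delta_0>0$ and $\rho<1$ such that, if $\delta\le\delta_0$ and $W$ is large, then at $\zeta=\omega$
\[
|g-m|+|\hat\zeta-\omega|\le C(\delta+W^{-2}),\qquad|h-m|\le\rho\delta+CW^{-2},\qquad|\partial_\zeta\hat\zeta|\le\rho .
\]
\end{lemma}

\begin{proof}
Let $\mathcal S[\mathbf R]=\E\X\mathbf R\X=\big(s_0\av{\mathbf R_{11}}+s\av{\mathbf R_{22}}\big)\oplus s\av{\mathbf R_{11}}$ for deterministic $\mathbf R$, and let $\mathcal S^\circ=\mathcal S[\G-\E\G]$. Gaussian integration by parts gives $\E\X\G=-\E\,\mathcal S[\G]\G$. Hence
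\begin{equation}\label{SD}
\hat{\mathbf M}^{-1}\E\G=1+\E[\mathcal S^\circ\G],\qquad\hat{\mathbf M}=\hat M\oplus\frac{-1}{\zeta+sg}.
\end{equation}
The last term in the first identity is a covariance of order $W^{-2}$. The lower block gives $h=-1/(\zeta+sg)+O(W^{-2})$, so $|h|\ge c$ and $\Im h=|h|^2\Im(\zeta+sg)+O(W^{-2})$. Thus $\Im\hat\zeta\ge c$, and $\hat MM^{-1}$ is bounded. The upper block now gives the first claim. In particular $g=\av{\hat M}+O(W^{-2})$.

Let $\zeta=\omega$, and put $u=\av{\hat MM}$ and $k=s_0+s^2hm$. Up to errors $O(W^{-2})$,
\[
h-m=shm(g-m),\qquad\hat\zeta-\omega=k(g-m),\qquad(1-uk)(g-m)=\av M-m .
\]
We have $\Im\hat\zeta\ge(s_0+s^2|h|^2)\Im g-O(W^{-2})$ and $s_0+s^2=(1-s)^2$. By the Cauchy--Schwarz inequality,
\[
|u|^2\le\frac{\Im\av{\hat M}}{\Im\hat\zeta}\cdot\frac{\Im\av M}\eta\le\frac{1+O(\delta+W^{-2})}{(s_0+s^2|h|^2)(1-s)},\qquad
|k|^2\le(s_0+s^2|h|^2)(1-s)^2 .
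\]
So $|uk|^2\le1-s+O(\delta+W^{-2})$, and $g-m$, $h-m$ and $\hat\zeta-\omega$ are all $O(\delta+W^{-2})$.

Up to errors of this size, $|u|$ and $|\av{\hat M^2}|$ are therefore at most $(1-s)^{-1}$, while $k$ and $s_0+s^2h^2$ are equal to $s_0+s^2m^2$. Since $|m|\le1$ and $\Im m\ge c$, we have $|s_0+s^2m^2|\le(1-s)^2-c'$. Hence $|1-uk|\ge s+c''$, which proves the bound on $h-m$. Finally, we differentiate the equations for $g$ and $h$ in $\zeta$, using Cauchy's formula for the errors. This gives
\[
\big(1-\av{\hat M^2}(s_0+s^2h^2)\big)\,\partial_\zeta\hat\zeta=sh^2+O(W^{-2}),
\]
and the last bound follows in the same way.
\end{proof}

In the next lemma, $\G'$ is either the adjoint $\G^*$, or the resolvent built from the same $(A,B)$ and other parameters $(\Sigma',z',\zeta')$. The matrices $M',\hat M'$ and the normalization of $v',w'$ are defined accordingly.

\begin{lemma}\label{lem:cov}
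There is a number $\varkappa=O(1)$ such that, for all normalized vectors,
\[
\E\big[v^*(G-\E G)w\cdot v'^*(G'-\E G')w'\big]=\frac\varkappa W\,(v^*\hat M\hat M'w')(v'^*\hat M'\hat Mw)+O(W^{-2}).
\]
If $\G'=\G^*$, $\zeta=\omega$ and $\delta\le\delta_0$, then $\varkappa=4W\theta\eta^2+O\big(\delta+y+(1+Q)/W\big)$.
\end{lemma}

\begin{proof}
For a deterministic matrix $\bD$, integration by parts gives
\begin{equation}\label{SD2}
\E[\G\bD\G']=\hat{\mathbf M}\Big(\bD\,\E\G'+\E\big[\mathcal S[\G\bD\G']\,\G'\big]+\E\big[\mathcal S^\circ\G\bD\G'\big]\Big).
\end{equation}
Take $\bD=wv'^*\oplus0$ and subtract $\E\G\,\bD\,\E\G'$ using \eqref{SD}. Let $\mathbf s=s_0\oplus s$ and $\Gamma=(\G'\mathbf s\G)_{11}$. The covariance in the statement equals
\[
\frac1W\E\big[(v'^*\Gamma w)(v^*\hat MG'w')\big]+\E\big[\mathcal S^\circ_{11}\,(v^*\hat MGw)\,v'^*(G'-\E G')w'\big].
\]
In the second term, write $v^*\hat MGw$ as its mean plus its fluctuation. Both contributions are $O(W^{-2})$. The first term is $W^{-1}(v'^*\E\Gamma\,w)(v^*\hat M\hat M'w')+O(W^{-2})$. Now apply \eqref{SD2} with $\G,\G'$ exchanged and $\bD=\mathbf s$. It gives
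\begin{equation}\label{Gamma}
v'^*\E\Gamma\,w=\varkappa\,v'^*\hat M'\hat Mw+O(W^{-2}),\qquad\varkappa=s_0+\E\,\mathcal S[\G'\mathbf s\G]_{11}.
\end{equation}
This proves the first claim.

For the second, we write $\approx$ for equality up to the stated error. The identity $\Im G=G^*(P+y)G+\eta\G_{21}^*\G_{21}$ gives $\E\av{\G_{21}^*\G_{21}}\approx(1-s)^{-1}$. Likewise $\av{\hat M^*\hat M}\approx(1-s)^{-1}$. The lower block of \eqref{SD2} with $\bD=1\oplus0$ gives $\E\av{\G_{21}\G_{21}^*}\approx s\,\E\av{GG^*}$. Since $\Gamma=s_0G^*G+s\G_{21}^*\G_{21}$, we get $\E\av\Gamma\approx(1-s)/s$. By \eqref{Gamma}, $\varkappa\approx(1-s)^2/s\approx4W\theta\eta^2$.
\end{proof}

\subsection{Consequences for the chain}

We return to the recursion \eqref{riccati} and take $\zeta=\omega$. Let $\delta_x=|\av{M_x}-m|$. The equation $m=-1/(\omega+sm)$ says that $m$ is the Stieltjes transform at $\omega$ of the semicircle law of variance $s$. So $\delta_1\prec1/W$, by the usual estimate for GUE resolvents away from the real axis. By Lemma~\ref{lem:mean}, $\delta_{x+1}\le\rho\delta_x+\Op(1/W)$ as long as $\delta_x\le\delta_0$. Therefore
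\begin{equation}\label{delta}
\delta_x\prec1/W\qquad\text{for all }x\le W^D .
\end{equation}
We drop the index $x$ from the matrices. Since $\hat M-M=(\hat\zeta-\omega)M\hat M$, the two lemmas give, for normalized vectors determined by the past,
\begin{align}
v^*(G-M)w&\prec W^{-1/2},\label{E1}\\
\E_x\,v^*(G-M)w&=e_x\,v^*M^2w+\Op(W^{-2}),\label{E2}\\
v^*(\partial_\zeta G)w&=\rho_x\,v^*M^2w+\Op(W^{-1/2}),\label{E3}\\
\E_x\big[v^*(G-M)w\cdot v'^*(G'-M')w'\big]&=\frac{\varkappa_x}W(v^*MM'w')(v'^*M'Mw)+\Op(W^{-2}).\label{E4}
\end{align}
Here $e_x\prec1/W$, and $|\rho_x|\le\rho$ outside an event of probability $O(W^{-D})$. To obtain \eqref{E3} we used Cauchy's formula. By the singular value decomposition, these estimates extend to $\tr\Delta(G-M)$ and $\tr\Delta\,\partial_\zeta G$, with the errors multiplied by $\|M\Delta M\|_1$.

\section{The absorption}\label{sec:Q}

\subsection{The Riccati equation}

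We mark the quantities at step $x+1$ by a superscript $+$. Put
\[
J=(P+y)^{1/2},\qquad R_0=1+2iJMJ,\qquad R=1+2iJGJ,\qquad F=J(G-M)J,\qquad Z=JM^2J .
\]
We have $P^+=B^*K^{-*}J^2K^{-1}B=B^*K^{-1}J^2K^{-*}B$. By \eqref{blocks},
\begin{equation}\label{transport}
M^{+*}P^+M^+=\G_{12}^*J^2\G_{12},\qquad M^+P^+M^{+*}=\G_{21}J^2\G_{21}^* .
\end{equation}
Computing $\Im G$ and $\Im M$, we find
\begin{equation}\label{ward}
\begin{gathered}
1-RR^*=4\eta J\G_{12}\G_{12}^*J,\\
\tilde T:=1-R_0R_0^*=4(\eta-y)JMM^*J,\qquad1-R_0^*R_0=4(\eta-y)JM^*MJ .
\end{gathered}
\end{equation}
One step of the chain thus splits into two.

First, $\tilde T$ has the same spectrum as $T+Y$, where $Y=4y(\eta-y)M^*M-(y/\eta)T$. Put $\bq_x=\bq+Q_x$. By \eqref{delta} and the formula for $\Im M$,
\begin{equation}\label{Y}
\|Y\|\le Cy,\qquad\tr Y=\theta q^2+\Op(y\bq_x).
\end{equation}
Second, $T^+$ has the same spectrum as
\begin{equation}\label{Tplus}
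1-RR^*=\tilde T+\Xi+\Xi^*-4FF^*,\qquad\Xi=-2iFR_0^* .
\end{equation}
Note that $\|R_0\|\le1$ and $\|JM\|_2^2=\|MJ\|_2^2\le C\bq_x$. So \eqref{E1} gives $\|F\|_2\prec\bq_x/\sqrt W$.

\begin{lemma}\label{lem:riccati}
We have $Q^+-\E_xQ^+\prec(\bq_x/W)^{1/2}$ and
\[
\E_xQ^+=Q+\theta(q^2-Q^2)+\Op\Big(\frac{|\tr R_0^*Z|}W+\frac{\bq_x^3}{W^2}\Big).
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{gauss}, since $Q^+=4\eta\|J\G_{12}\|_2^2$ and $\|M^*J^2M\|_2^2\le C\bq_x$. For the second, take the trace in \eqref{Tplus}. By \eqref{E2}, $\E_x\tr\Xi=-2ie_x\tr R_0^*Z+\Op(\bq_x/W^2)$. By \eqref{E4}, \eqref{ward} and the value of $\varkappa$, we have $4\E_x\|F\|_2^2=\theta(\tr\tilde T)^2+\Op(\bq_x^3/W^2)$. We conclude by \eqref{Y}.
\end{proof}

We now prove that $Q_x\prec\bq$, using only the crude bound $|\tr R_0^*Z|\le C\bq_x$. Let $0<\varepsilon<\epsilon/4$ and $\hat q=W^\varepsilon\bq$, so that $\hat q\le CW^{1-\epsilon/4}$. Discard an event of probability $O(W^{-D})$. While $Q_x\le\hat q$, the martingale increments are at most $W^{\varepsilon/10}(\hat q/W)^{1/2}$, and a single step increases $Q_x$ by at most $\hat q/4$. While $\hat q/4\le Q_x\le\hat q$, the drift is at most $-c\hat q^2/W$. To cross from $\hat q/2$ to $\hat q$ in $j$ steps without dropping below $\hat q/4$, the martingale must increase by $\hat q/2+cj\hat q^2/W$. By Azuma's inequality this has probability at most $\exp(-cW^{\varepsilon})$. Since $Q_1=0$, a union bound proves the claim. From now on we replace $\bq_x$ by $\bq$.

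\begin{proof}[Proof of \eqref{Q2}]
Let $q\ge1$ and $X_x=Q_x-q$. By Lemma~\ref{lem:riccati},
\[
\E_xX_{x+1}=\big(1-\theta(Q_x+q)\big)X_x+\Op\Big(\frac qW\Big(1+\frac{q^2}W\Big)\Big),
\]
and the conditional variance is $\Op(q/W)$. Hence
\[
\E X_{x+1}^2\le(1-cq/W)\,\E X_x^2+\Op\big(qW^{-1}(1+q^2/W)^2\big).
\]
Thus $\E|X_x|\prec qe^{-c'qx/W}+1+q^2/W$. Averaging over $x$ gives \eqref{Q2}.
\end{proof}

\subsection{Relaxation of the oscillating terms}

The quantities in the next lemma are derivatives with respect to the lead $\zeta$. They are contracted at each step because $|\rho_x|\le\rho$.

\begin{lemma}\label{lem:relax}
For $x\le W^D$,
\[
\|Z\|_2\prec\frac{\bq}{\sqrt W},\qquad|\tr R_0^*Z|+y\,|\tr\dot\Sigma M^2|\prec\frac{\bq}{\sqrt W}+\frac{\bq^2}W .
\]
\end{lemma}

\begin{proof}
We introduce three sequences $\chi_x$. Each vanishes at $x=1$ and satisfies $|\chi^+|\le\rho|\chi|+\Op(\cdot)$, with the error claimed in the statement.

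Let first $\chi=\|P^{1/2}M^2P^{1/2}\|_2$. Then $\|Z\|_2^2\le\chi^2+C(yQ+y^2W)$, so $\|Z\|_2\le\chi+\Op(\bq/\sqrt W)$. By \eqref{transport} and \eqref{E3},
\[
\chi^+=\|J\G_{12}\G_{21}J\|_2=\|J(\partial_\zeta G)J\|_2\le\rho\|Z\|_2+\Op(\bq/\sqrt W).
\]

Next, let $\chi$ be the derivative $\partial_\zeta$ at $\omega$ of $4\Im\zeta\,\|P^{1/2}M(\zeta)\|_2^2$. The identities \eqref{transport} and \eqref{ward} hold with any $\zeta$ in place of $\omega$. Differentiating the traces in \eqref{ward} gives
\[
-2i\tr R_0^*Z=\chi+O(Wy),\qquad\chi^+=-2i\tr\big(R^*J(\partial_\zeta G)J\big).
\]
Replacing $R$ by $R_0$ costs at most $C\|F\|_2\|J(\partial_\zeta G)J\|_2\prec\bq^2/W$. By \eqref{E3}, we get $\chi^+=\rho_x\chi+\Op(\bq/\sqrt W+\bq^2/W)$.

Finally, let $\chi=y\tr\dot\Sigma M^2$. We have $\dot\Sigma^+=B^*K^{-1}(\dot\Sigma-1)K^{-1}B$, so $\chi^+=y\tr(\dot\Sigma-1)\partial_\zeta G$. By \eqref{E3} and \eqref{dot}, $\chi^+=\rho_x\chi+\Op(\bq/\sqrt W+Wy)$.
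\end{proof}

\begin{proof}[Proof of \eqref{Q1}]
We may assume $q\le1$. Then the error in Lemma~\ref{lem:riccati} is $\Op(W^{-3/2})$. Summing over $x$, and using $Q_1=0\le Q_{L+1}$, we get $L^{-1}\sum_{x\le L}\E Q_x^2\le q^2+\Op(W^{-1/2})$.
\end{proof}

\subsection{The exact mean: proof of \texorpdfstring{\eqref{Q3}}{the third estimate}}

Let $r=W^{-c_0}$, where $c_0$ is a small absolute constant. We may assume $\bq\le1/r$, since otherwise \eqref{Q3} is trivial. On the rectangle $\Omega=\{-1+r\le a\le0\le b\le1/r\}$, consider
\[
\Psi_x(a,b)=\frac{\det(1+aT_x)}{\det(1+bT_x)} .
\]
We have $0\le\Psi_x\le1$, $|\nabla\Psi_x|\le CQ_x$ and $|\Psi_x-1|\le(b-a)Q_x$. Define
\[
\mathcal H=-\partial_a\,a(a+1)\partial_a+\partial_b\,b(b+1)\partial_b+q^2(a-b).
\]
This operator is symmetric, and it is elliptic in the interior of $\Omega$. Exponents $C$ below are absolute constants.

\begin{lemma}\label{lem:generator}
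On $\Omega$,
\[
\E_x\Psi_{x+1}-\Psi_x=\theta\,(a-b)\,\mathcal H\frac{\Psi_x}{a-b}+\Op\big((b-a)r^{-C}W^{-3/2}\big).
\]
\end{lemma}

\begin{proof}
Call \emph{negligible} a term of the size of the stated error. We have $\log\Psi=\tr\phi(T)$, where $\phi(u)=\log(1+au)-\log(1+bu)$. The first three derivatives of $\phi$ on $[0,1]$ are $O((b-a)r^{-3})$. By \eqref{Y}, passing from $T$ to $\tilde T$ adds $\theta q^2(a-b)$ to $\log\Psi$, up to a negligible term. In terms of order $1/W$, we need not distinguish $\tilde T$ from $T$.

Let $U_a=(1+a\tilde T)^{-1}$ and $X=\Xi+\Xi^*-4FF^*$, so that $\|X\|_2\prec\bq/\sqrt W$. By \eqref{Tplus}, passing from $\tilde T$ to $T^+$ adds to $\log\Psi$ the quantity
\[
\xi=\tr\big((aU_a-bU_b)X\big)-\frac{a^2}2\tr(U_aXU_aX)+\frac{b^2}2\tr(U_bXU_bX),
\]
up to a negligible term. Let $U,U'\in\{U_a,U_b\}$. As $\|U-1\|_2\prec r^{-C}$, Lemma~\ref{lem:relax} gives $\|Z\|_2+|\tr R_0^*UZ|\prec r^{-C}W^{-1/2}$. By \eqref{E2} and \eqref{E4}, the three quantities
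\[
\E_x\tr(U\Xi),\qquad\E_x\tr(U\Xi U\Xi),\qquad\E_x[\tr(U\Xi)\tr(U'\Xi)]
\]
are therefore $\Op(r^{-C}W^{-3/2})$. By \eqref{E4} and \eqref{ward}, the main term of $\E_x[\Xi_{ij}\overline{\Xi_{kl}}]$ is $\theta\,\tilde T_{ik}(\tilde T-\tilde T^2)_{lj}$. Hence, up to $\Op(r^{-C}W^{-3/2})$,
\begin{align*}
4\,\E_x\tr(UFF^*)&=\theta\,Q\tr(UT),\\
\E_x\tr(U\Xi U\Xi^*)&=\theta\tr(UT)\tr\big(UT(1-T)\big),\\
\E_x\big[\tr(U\Xi)\overline{\tr(U'\Xi)}\big]&=\theta\tr\big(UU'T^2(1-T)\big).
\end{align*}
Put $p_a=\tr(U_aT)=\partial_a\log\Psi$ and $p_b=\tr(U_bT)=-\partial_b\log\Psi$. Note that $a\tr(U_aT(1-T))=(a+1)p_a-Q$. Since $\xi\prec(b-a)r^{-C}W^{-1/2}$, we may expand $e^\xi$ to second order. Up to a negligible term, $\E_x\Psi_{x+1}-\Psi_x$ equals
\[
\theta\Psi\Big\{q^2(a-b)-a(a+1)p_a^2+b(b+1)p_b^2+\tr\big((aU_a-bU_b)^2T^2(1-T)\big)\Big\}.
\]
Partial fractions give
\[
ab\tr\big(U_aU_bT^2(1-T)\big)=\frac{a(b+1)p_b-b(a+1)p_a}{a-b}-Q ,
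\]
whose limit as $b\to a$ is $p_a-a(a+1)\partial_ap_a-Q$. The terms $Q$ cancel, and the previous expression becomes $\theta$ times
\begin{equation}\label{PDE}
q^2(a-b)\Psi-a(a+1)\Psi_{aa}+b(b+1)\Psi_{bb}+\Big(1+\frac{2b(a+1)}{a-b}\Big)\Psi_a-\Big(1-\frac{2a(b+1)}{a-b}\Big)\Psi_b .
\end{equation}
This is $(a-b)\mathcal H\frac\Psi{a-b}$, because the differential part of $\mathcal H$ annihilates $1/(a-b)$.
\end{proof}

We compare $\Psi_x$ with the function
\begin{equation}\label{Psistar}
\Psi^*(a,b)=\kappa_aI_1(\kappa_a)K_0(\kappa_b)+\kappa_bK_1(\kappa_b)I_0(\kappa_a),\qquad\kappa_a=2q\sqrt{1+a},\quad\kappa_b=2q\sqrt{1+b}.
\end{equation}
The Wronskian identity gives $\Psi^*(a,a)=1$, and $\partial_a\Psi^*(0,0)=\Phi(q)$. Moreover \eqref{PDE} vanishes for $\Psi^*$. To see this, put $\lambda=2q^2I_0(\kappa_a)K_0(\kappa_b)$ and $\lambda'=\frac12\kappa_a\kappa_bI_1(\kappa_a)K_1(\kappa_b)$. Bessel's equation gives
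\begin{align*}
\Psi^*_a&=\lambda+\frac{\lambda'}{1+a},&\Psi^*_{aa}&=\frac{q^2\Psi^*}{1+a}-\frac{\lambda'}{(1+a)^2},\\
\Psi^*_b&=-\lambda-\frac{\lambda'}{1+b},&\Psi^*_{bb}&=\frac{q^2\Psi^*}{1+b}+\frac{\lambda'}{(1+b)^2}.
\end{align*}
On substituting in \eqref{PDE}, the coefficients of $\Psi^*$, $\lambda$ and $\lambda'$ all vanish.

Now let
\[
\psi=\frac1{a-b}\Big(\frac1L\sum_{x\le L}\E\Psi_x-\Psi^*\Big).
\]
The expression in brackets is analytic and vanishes on $a=b$. So $\psi$ is smooth on $\Omega$, and $\psi(0,0)=\overline Q-\Phi(q)$. Summing Lemma~\ref{lem:generator} over $x$ gives
\begin{equation}\label{Hpsi}
|\mathcal H\psi|\prec r^{-C}W^{-1/2}+\bq\,W/L\qquad\text{on }\Omega .
\end{equation}

The function $\mathsf u=\Psi^*/(b-a)$ is a fundamental solution of $\mathcal H$ with pole at the corner $(0,0)$. Indeed, $\mathcal H\mathsf u=0$ away from the corner, and the conormal flux of $1/(b-a)$ through each small segment $\{b-a=\text{const}\}$ tends to $-1$. Green's formula gives
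\[
\psi(0,0)=-\iint_\Omega\mathsf u\,\mathcal H\psi\,da\,db+\text{boundary terms}.
\]
The sides $a=0$ and $b=0$ do not contribute, since the conormal derivative vanishes there. The standard bounds on Bessel functions give
\[
|\Psi^*|+|\nabla\Psi^*|\le C(q+q^{-1})^C(1+b)^Ce^{-2q(\sqrt{1+b}-1)} .
\]
Hence $\iint_\Omega|\mathsf u|\le C(q+q^{-1})^C$. The side $a=-1+r$ contributes $\Op(r(q+q^{-1})^C)$, because $|a(a+1)|\le r$ there. The side $b=1/r$ contributes no more, by the exponential decay. Thus \eqref{Hpsi} yields
\[
|\overline Q-\Phi(q)|\prec(q+q^{-1})^C\big(r+r^{-C}W^{-1/2}+W/L\big).
\]
For small $c_0$ this is \eqref{Q3}. The proof of Proposition~\ref{prop:Q} is complete.\qed

\section{Fluctuations of the open chain}\label{sec:var}

In this section we prove Proposition~\ref{prop:var}. With the constants of Proposition~\ref{prop:Q}, let
\[
\beta=\frac{\min(c_0,\alpha)}{2C_0+4},\qquad\gamma=\frac\beta{20}.
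\]
Write $q_\ell=\sqrt{t_*\ell}$. Then $q_\ell\ge cW^{-\gamma/4}$, $W/L\asymp W^{-\alpha}q_\ell$ and
\begin{equation}\label{sigma}
\sigma^2\asymp\frac LW\min(q_\ell,q_\ell^2)\ge cW^{-\gamma/2}\,\frac LW(1+q_\ell),\qquad\sigma^2\ge W^{\alpha/2}.
\end{equation}

\subsection{The martingale}

At step $x$ we have $\det\G^{-1}=\det K\det(\Sigma^+-\omega)$. Taking logarithmic derivatives in $z$ and summing, we get
\[
\dot\Lambda_L=-\dot\omega\tr M_L+\sum_{x<L}\Big(\tr\dot\Sigma_x(G_x-M_x)-\tr G_x\Big).
\]
By \eqref{delta} and Lemma~\ref{lem:mean}, both $\tr M_L$ and $\tr G_x$ equal $Wm+\Op(1)$. By \eqref{E2}, \eqref{dot} and Lemma~\ref{lem:relax},
\[
y\,\E_x\tr\dot\Sigma(G-M)\prec\bq\,W^{-3/2}+\bq^2W^{-2}\le C\big(\bq\,W^{-3/2}+y\big).
\]
Our choice of $L$ gives $L(y+\bq W^{-3/2})\le W^{-\epsilon/4}$. Therefore
\begin{equation}\label{martingale}
\mathcal X(z)=\sum_{x<L}\xi_x(z)+\Op\big(W^{-\epsilon/4}/y\big),\qquad\xi_x=\tr\dot\Sigma_x(G_x-\E_xG_x).
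\end{equation}
The $\xi_x$ are martingale differences. By \eqref{gauss} and \eqref{dot}, $y^2\,\E_x|\xi_x|^2\le CQ_x/W$ and $y^2|\xi_x|^2\prec\bq/W$. Burkholder's inequality gives $y^2|\mathcal X|^2\prec L\bq/W+1$, which implies (d) by \eqref{sigma}. By \eqref{Q1},
\[
y^2\,\E|\mathcal X|^2\prec\frac LW\big(q+W^{-1/4}\big)+1 .
\]
This implies (c), since $q\le CW^{-\gamma/2}q_\ell$ there.

\subsection{Proof of (a)}

Let $W^{-\gamma}\ell/2\le y\le C\ell$. Then $q\ge cW^{-3\gamma/4}$ and $W/L\le CW^{-\alpha+\gamma/2}q$. We apply \eqref{Q3} if $q\le W^\beta$, and \eqref{Q2} otherwise. In both cases
\begin{equation}\label{Qfinal}
|\overline Q(z)-\Phi(q)|\prec W^{-\beta}\bq .
\end{equation}
Here $t_*$ may be evaluated at $E$ instead of $\Re z$, since this changes $\Phi$ by $O(\ell\bq)$.

Fix a point $z_0$ as in (a), and let $y,\eta,q$ refer to $z_0$. By \eqref{E4} and \eqref{dot}, and since $\dot M=-M\dot\Sigma M+\dot\omega M^2$,
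\begin{equation}\label{condvar}
\E_x|\xi_x|^2=4\theta\eta^2\|\dot M_x\|_2^2+\Op\Big(\frac{\bq^2}{W^2y^2}\Big).
\end{equation}
On the disc $|z-z_0|\le y/2$, keeping $\eta$ fixed, define
\[
\mathcal Q(z)=\frac1{L-1}\sum_{x<L}\E\Big[4\eta\Im\tr M_x(z)-4\eta^2\|M_x(z)\|_2^2\Big].
\]
The bracket equals $Q_x(z)+O(Wy)$. Hence \eqref{Qfinal} holds on the disc with $\mathcal Q$ in place of $\overline Q$. Since $M_x$ is holomorphic,
\[
-\partial_z\partial_{\bar z}\mathcal Q=\frac{4\eta^2}{L-1}\sum_{x<L}\E\|\dot M_x\|_2^2 .
\]
By \eqref{dot} and Cauchy's formula, the $j$-th derivative of $M_x$ has operator norm $O(y^{-j})$ and, for $j\ge1$, trace norm $\Op(\bq y^{-j})$. So the third derivatives of $\mathcal Q$ are $\Op(\bq y^{-3})$. The same holds for $\Phi(\sqrt{t_*\Im z})$. We approximate second derivatives by finite differences of step $\frac12W^{-\beta/3}y$. Using \eqref{Qfinal} and \eqref{Phi}, we obtain
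\[
-\partial_z\partial_{\bar z}\mathcal Q(z_0)=-\frac14\partial_y^2\,\Phi(\sqrt{t_*y})+\Op\Big(\frac{W^{-\beta/3}\bq}{y^2}\Big),\qquad
-\partial_y^2\,\Phi(\sqrt{t_*y})=2t_*\int_0^\infty e^{-2ty}\K(t/t_*)\,dt .
\]
The main term has order $\min(q,q^2)/y^2\ge cW^{-3\gamma/2}\bq/y^2$. It therefore dominates the error. Multiplied by $\theta$, it also dominates the error in \eqref{condvar}. Since $\theta t_*/2=2\pi\varrho W$, we conclude that
\[
\sum_{x<L}\E|\xi_x(z_0)|^2=(1+o(1))\,\mathcal C(z_0,z_0).
\]
Finally $y^2\mathcal C(z_0,z_0)\ge1$, so the error in \eqref{martingale} is negligible. This proves (a).

\subsection{Proof of (b)}

We mark the quantities at $z'$ with a prime. The points $z,z'$ are at bounded hyperbolic distance. So \eqref{herglotz} shows that $P'$ is comparable to $P$, and that $\Sigma'-\Sigma$, $\ell\dot\Sigma$ and $\ell\dot\Sigma'$ all have the form $P^{1/2}VP^{1/2}$ with $\|V\|\le C$. By \eqref{E4},
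\[
\E_x[\xi_x\xi_x']=\frac{\varkappa_x}W\tr\big(\dot\Sigma MM'\dot\Sigma'M'M\big)+\Op\Big(\frac{\bq^2}{W^2\ell^2}\Big).
\]
The trace is at most $C\ell^{-2}\|P^{1/2}MM'P^{1/2}\|_2\|P^{1/2}M'MP^{1/2}\|_2$. The resolvent identity reads
\[
M'P^{1/2}=MP^{1/2}\big(1-VP^{1/2}M'P^{1/2}\big)+(\omega'-\omega)MM'P^{1/2}.
\]
With \eqref{basic} and Lemma~\ref{lem:relax}, it gives
\[
\|P^{1/2}MM'P^{1/2}\|_2\le C\|Z\|_2+C\ell\sqrt{Q'}\prec\bq/\sqrt W .
\]
The other factor is bounded in the same way. Hence $\sum_{x<L}\E[\xi_x\xi_x']\prec L\bq^2/(W\ell)^2$. This is $o(\sigma^2/\ell^2)$, by \eqref{sigma} and $\bq/W\le CW^{-\epsilon/2}$. Together with \eqref{martingale} and (a), it proves (b).\qed

\appendix
\section{Boundary terms}\label{app}

Here $z=E$ is real. Let $d\in\{1,2\}$. Let $\X$ be a Gaussian Hermitian matrix with $d\times d$ blocks, whose entries in block $(i,j)$ have variance $s_{ij}/W$. We take $s_{11}=1-s$ if $d=1$, and $s_{11}=s_{22}=s_0$, $s_{12}=s_{21}=s$ if $d=2$. In both cases $\sum_js_{ij}=1-s$.

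\begin{lemma}\label{lem:close}
Let $\bS=\bigoplus_{i\le d}\Sigma^{(i)}$ be Hermitian and independent of $\X$, with $\av{(\Sigma^{(i)}-\omega)^{-1}}-m\prec1/W$. Then
\[
\nu(\bS+\X-E)+\tfrac1\pi\Im\tr\log(\bS-\omega)
\]
differs from its expectation by $\Op(1)$.
\end{lemma}

\begin{proof}
Let $\X_t$ be the matrix Brownian motion with $\X_1$ distributed as $\X$. Put
\[
\omega_t=E+(1-t)(1-s)m,\qquad\eta_t=\Im\omega_t=(1-t)\eta,\qquad\G_t=(\bS+\X_t-\omega_t)^{-1},
\]
and let $u_i=\av{(\G_t)_{ii}}-m$ and $\delta_t=\max_i|u_i|$. It\^o's formula gives
\begin{align*}
du_i&=d\mathcal M_i+\sum_{j,k}\av{\G_{ij}\G_{ji}}\,s_{jk}u_k\,dt,\\
d\tr\log\G_t^{-1}&=\tr(\G_t\,d\X_t)-\frac W2\sum_{j,k}s_{jk}u_ju_k\,dt+\mathrm{const}\cdot dt,
\end{align*}
where $d\mathcal M_i=-\av{(\G_t\,d\X_t\,\G_t)_{ii}}$. Fix $\varepsilon>0$ and let $1-t_1=W^{-1+\varepsilon}$. Stop at time $t_1$, or earlier if $\delta_t$ reaches $W^{\varepsilon/2}/(W(1-t))$.

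We have $\G_t\G_t^*=\G_t^*\G_t=\Im\G_t/\eta_t$. So the quadratic variation of $\mathcal M_i$ grows at rate $O(W^{-2}\eta_t^{-3})$, and $\mathcal M_i(t)\prec1/(W(1-t))$. The same identity bounds the drift of $u_i$ by $(1+C\delta_t)\delta_t/(1-t)$. Before the stopping time, $\int\delta_t\,dt/(1-t)\le1$. Gronwall's lemma then gives $\delta_t\prec1/(W(1-t))$. In particular, the process reaches time $t_1$ outside an event of probability $O(W^{-D})$.

In the second equation, the martingale has quadratic variation $O(\log W)$, and the random part of the drift integrates to $\Op(1)$. Since $\X_{t_1}$ has the law of $\sqrt{t_1}\,\X$, we obtain
\[
\tr\log(\mathbf K-i\eta_{t_1})=\tr\log(\bS-\omega)+\mathrm{const}+\Op(1),\qquad\mathbf K=\bS+\sqrt{t_1}\,\X-\Re\omega_{t_1}.
\]
By \eqref{minami}, the number of eigenvalues $\lambda_j$ of $\mathbf K$ in $[-r,r]$ is $\Op(1+Wr)$. Summing over dyadic $r$, we get
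\[
\Big|\nu(\mathbf K)+\tfrac1\pi\Im\tr\log(\mathbf K-i\eta_{t_1})\Big|\le C\sum_j\min\Big(1,\frac{\eta_{t_1}}{|\lambda_j|}\Big)\prec W^\varepsilon .
\]
Also $\|\mathbf K-(\bS+\X-E)\|\prec W^{-1+\varepsilon}$, so $\nu(\mathbf K)-\nu(\bS+\X-E)\prec W^\varepsilon$. As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Inertia is additive under Schur complements, so
\[
\nu(H-E)=\nu(H^{(n-1)}-E)+\nu(\Sigma_n+A_n+A_{n+1}-E).
\]
The first term equals $-\pi^{-1}\Im\tr\log(H^{(n-1)}-E-i0)$. By \eqref{delta}, Lemma~\ref{lem:close} with $d=1$ applies to the second. This proves the first claim.

For the second claim, eliminate from $H$, $H'$ and $H''$ all blocks other than $x$ and $x+1$. The eliminated parts contribute equally to $\nu(H-E)$ and to $\nu(H'-E)+\nu(H''-E)$. They leave behind $\Sigma^{(1)}=\Sigma_x$, and the matrix $\Sigma^{(2)}$ obtained by running \eqref{riccati} from the right end. Both satisfy \eqref{delta}. Apply Lemma~\ref{lem:close} with $d=2$ to what remains of $H$, and with $d=1$ to what remains of $H'$ and of $H''$. The logarithms cancel.
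\end{proof}

\end{document}
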